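\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\ee}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Sharp loss of regularity for the CH equation on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1<s\le 3/2$ and $s_*=(5s-3)/(4s-2)<s$. For generic data in $H^s(\rr)$, every finite energy weak solution of the Camassa-Holm equation is shown to lie outside $H^{s_*}(\rr)$ at almost every positive time. Hence the Cauchy problem generically has no solution in $H^s$. The exponent is exact: for all data in $H^s$, the conservative and the dissipative solutions belong to $L^2([0,T];H^r)$ for every $r<s_*$ and every $T$, and depend continuously on the data in this space. For $7/6\le s\le 3/2$, a local solution in $H^s$ exists if and only if the initial slope is bounded below. For $s<7/6$, solutions in $C([0,T];H^s)$ are not unique.
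\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the initial value problem for the Camassa-Holm equation (CH),
\begin{equation}\label{CH}
\p_tu+u\p_xu+\p_xP=0,\qquad P\doteq\frac12e^{-|x|}*\Big[u^2+\frac12(\p_xu)^2\Big],
\end{equation}
\begin{equation}\label{data}
u(0,x)=u_0(x),\qquad x\in\rr,\ t\ge0 .
\end{equation}
The equation goes back to Fuchssteiner and Fokas \cite{ff} and to Camassa and Holm \cite{ch}, who derived it as a model for shallow water. Its smooth solutions conserve the $H^1$ norm, but they may break, in the sense that the slope tends to $-\infty$ in finite time \cite{ch,ce}. By a \emph{weak solution} on $[0,T]$ we mean any function
$$u\in C([0,T];L^2(\rr))\cap L^\infty([0,T];H^1(\rr))$$
satisfying \eqref{data} and, in the sense of distributions, \eqref{CH}. No energy or entropy condition is imposed.

For $s>3/2$ the problem is locally well-posed in $H^s(\rr)$ by the work of Li and Olver \cite{lo}, and Himonas and Kenig \cite{hk} showed that its solution map is not uniformly continuous. For $s=1$, global weak solutions were found by Xin and Zhang \cite{xz}. Bressan and Constantin \cite{bc1,bc2} constructed two distinguished ones, the \emph{conservative} and the \emph{dissipative} solution. The range $1<s\le3/2$ was recorded as open in \cite{hk}. What is known there concerns sequences of solutions. Byers \cite{by} showed that for $s<3/2$ data of small $H^s$ norm can have arbitrarily short lifespan, and Guo, Liu, Molinet and Yin \cite{glmy} proved norm inflation in $H^{3/2}$. These results do not say whether a given datum in $H^s$ has a solution in $H^s$, or how regular its weak solutions are.

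We answer both questions. Let
\begin{equation}\label{sstar}
s_*\doteq\frac{5s-3}{4s-2}=1+\frac{s-1}{4s-2},
\end{equation}
so that $1<s_*<s$. For example, $s_*=9/8$ when $s=3/2$.

\begin{theorem}\label{loss}
Let $1<s\le3/2$. There is a dense $G_\delta$ set $\mathcal G\subset H^s(\rr)$ such that for every $u_0\in\mathcal G$, every $T>0$ and every weak solution $u$ of \eqref{CH}--\eqref{data} on $[0,T]$,
$$u(t)\notin H^{s_*}(\rr)\quad\text{for almost every }t\in[0,T].$$
The loss also occurs locally. If $M=\sup_t\|u(t)\|_{H^1}$, then for almost every $t\le\min\{T,1/(10M)\}$ there is no interval of length greater than $2Mt$ on which $u(t)$ is of class $H^{s_*}$.
\end{theorem}

In particular, for these data there is no solution in $C([0,T];H^s)$, however small $T$ is. The next theorem shows that $s_*$ cannot be lowered, and that below $s_*$ there is a global and continuous solution map.

\begin{theorem}\label{reg}
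Let $1<s\le2$ and $1<r<s_*$. For $u_0\in H^s(\rr)$ let $u$ be the conservative solution, or let $u$ be the dissipative solution. In either case, $u_0\mapsto u$ is a continuous map from $H^s(\rr)$ into $L^2([0,T];H^r(\rr))$ for every $T>0$, and it is bounded on bounded sets. Moreover, the Hausdorff dimension of the set of exceptional times satisfies
\begin{equation}\label{dim}
\dim\{t\ge0:\ u(t)\notin H^r(\rr)\}\le\frac{r-1}{s_*-1}.
\end{equation}
\end{theorem}

Finally, for $s\ge7/6$ we identify the data which do have a solution in $H^s$.

\begin{theorem}\label{thr}
{\rm(a)} Let $7/6\le s\le3/2$ and $u_0\in H^s(\rr)$. The problem \eqref{CH}--\eqref{data} has a solution in $C([0,T];H^s)$ for some $T>0$ if and only if $u_0'$ is essentially bounded below. This solution is unique.

{\rm(b)} There are $T>0$ and two different weak solutions with the same compactly supported datum, both of which belong to $C([0,T];H^s)$ for all $s<7/6$. The slope of this datum is not bounded below.
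\end{theorem}

Uniqueness in $H^{7/6}$ is due to Guo and Ye \cite{gy}, and we include a short proof only for completeness. Part (b) shows that their exponent is optimal.

The result closest to Theorem \ref{loss} is due to Guelmame and Houamed \cite{gh} and concerns the explicitly solvable Hunter-Saxton equation. For $1<s\le3/2$ they construct a datum whose dissipative solution is unbounded in $\dot H^s$ near $t=0$. Their theorem does not address other weak solutions or the size of the loss. An instantaneous loss of a fixed amount of Sobolev regularity was found for the planar Euler equations by C\'ordoba, Mart\'inez-Zoroa and O\.za\'nski \cite{cmo}, by a different mechanism. As for Theorem \ref{reg}, Xin and Zhang \cite{xz} proved that their solutions satisfy $\p_xu\in L^q_{loc}$ in space-time for $q<3$. The singularities arising from generic or special smooth data are described in \cite{lz,kky}. We know of no earlier estimate in $H^r$, $r>1$, that holds through wave breaking for all data in $H^s$. The value $s_*=7/6$ at $s=2$ is the regularity of the cusp $|x|^{2/3}$, which is familiar from the traveling waves used in \cite{hmp}.

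The exponent \eqref{sstar} can be guessed as follows. A slope in $H^{s-1}$ may oscillate with wavelength $h$ and amplitude $\ee=h^{s-1}$. If its values fill a half-line $(-\infty,0]$, then at any time a set of particles of measure about $\ee$ is within time $\ee$ of breaking. These particles keep their energy and are compressed by the factor $\ee^2$. Thus energy $\ee$ is found at wavelength $h\ee^2$, and the relation $\ee(h\ee^2)^{-2(r-1)}=1$ gives $r=s_*$.

The main difficulty in proving Theorem \ref{loss} is that a general weak solution has no flow map, and may create or destroy energy. We use the renormalization method of DiPerna and Lions \cite{dl} to follow the level sets of the slope between two characteristics. The nonlocal term is unknown, but it has bounded variation. We build data by a repeated zigzag refinement, like that in Bolzano's nowhere differentiable function, and show that a perturbation of small variation cannot remove their oscillations. For Theorem \ref{reg} we approximate $\p_xu$ by a function whose signed square has controlled total variation. This quantity does not increase under a monotone change of variables, however degenerate.

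Other results at low regularity include well-posedness in $B^{3/2}_{2,1}$ \cite{da} and for Lipschitz data \cite{dkt,lps}, and the uniqueness theorems for conservative and dissipative solutions in \cite{bcz,ja2,gr}. Characteristics of general weak solutions were studied by Jamr\'oz \cite{ja1}.

In section 2 we prove the estimates that hold for all weak solutions and recall the solutions of Bressan and Constantin. In section 3 we construct the initial data, and in section 4 we bound the $H^{s_*}$ norm of their solutions from below. Section 5 contains the upper bound. Theorems \ref{loss} and \ref{reg} are proved in section 6, and Theorem \ref{thr} in section 7.

\section{Weak solutions}

Throughout the paper we write
\begin{equation}\label{exps}
\alpha\doteq s-1,\qquad \sigma\doteq s_*-1=\frac{\alpha}{2+4\alpha},\qquad\text{so that}\quad 2\sigma=\alpha(1-4\sigma).
\end{equation}
For an interval $J$ and $0<\rho<1$ we use the $H^\rho$ seminorm
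$$[F]_{\rho,J}^2\doteq\int_J\int_J\frac{|F(x)-F(x')|^2}{|x-x'|^{1+2\rho}}\,dx'dx,\qquad [F]_\rho\doteq[F]_{\rho,\rr}.$$

Let $u$ be a weak solution on $[0,T]$, and put
$$M\doteq\sup_t\|u(t)\|_{H^1},\qquad w\doteq\p_xu,\qquad K\doteq u^2-P .$$
By \eqref{CH}, $u$ is Lipschitz in $t$ with values in $L^2$. Hence it is H\"older continuous in $(t,x)$. At each time
\begin{equation}\label{Kbd}
\|u\|_{L^\infty}\le M,\qquad\|K\|_{L^\infty}\le M^2,\qquad\|K\|_{W^{1,1}}+\|K\|_{H^1}\le CM^2 .
\end{equation}
Differentiating \eqref{CH} gives
\begin{equation}\label{weq}
\p_tw+\p_x(uw)=K+\tfrac12w^2 .
\end{equation}
Let $X(t,\xi)$ be the minimal solution of $\dot X=u(t,X)$, $X(0)=\xi$. It is nondecreasing in $\xi$, and $|X(t,\xi)-\xi|\le Mt$. For $J=[\xi_1,\xi_2]$ we set
$$J(t)\doteq[X(t,\xi_1),X(t,\xi_2)].$$
Intervals with disjoint interiors are carried to intervals with disjoint interiors.

\begin{lemma}\label{ren}
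Let $\beta(t,x,\omega)$ be a $C^1$ function of $x$, $\omega$ and finitely many Lipschitz functions of $t\in[0,t_1]$, where $t_1\le T$. Assume that $|\beta_\omega|\le C$ and $|\beta|+|\beta_t|+|\beta_x|\le C(1+|\omega|)$. Then for every compact interval $J$
\begin{equation}\label{renid}
\int_{J(t)}\beta\,dx\,\Big|_{t=0}^{t=t_1}
=\int_0^{t_1}\!\!\int_{J(t)}\Big[\beta_t+u\beta_x+w\beta+\Big(K-\frac{w^2}2\Big)\beta_\omega\Big]dxdt,
\end{equation}
where $\beta$ and its derivatives are evaluated at $\omega=w(t,x)$.
\end{lemma}

\begin{proof}
Let $j_h$ be a standard mollifier in $x$ and $w^h=j_h*w$. Since $w(t)=\p_xu(t)\in L^2$, the commutator $\p_x(uw^h)-j_h*\p_x(uw)$ is bounded in $L^1$ by $CM^2$ and tends to zero in $L^1_{loc}$ for each $t$, see \cite[Lemma II.1]{dl}. So \eqref{weq} gives
$$\p_tw^h+u\p_xw^h=K-\tfrac12w^2+F_h,\qquad F_h\to0\ \text{ in }L^1_{loc}([0,T]\times\rr).$$
The function $B=\beta(t,x,w^h)$ is locally Lipschitz, and the endpoints of $J(t)$ move with velocity $u$. Therefore $\frac d{dt}\int_{J(t)}B\,dx=\int_{J(t)}[\p_tB+\p_x(uB)]\,dx$. We integrate in $t$ and let $h\to0$. Since $w^h(t)\to w(t)$ in $L^2$ for every $t$, the bounds on $\beta$ give \eqref{renid}.
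\end{proof}

We shall use the truncated squares $\Theta_n(z)\doteq z_+^2-(z-n)_+^2$. Our first application is an endpoint form, valid for all weak solutions, of the higher integrability found in \cite{xz}.

\begin{lemma}\label{L3}
For every $N>0$ we have
$$\int_0^T|\{x:w(t,x)\le-N\}|\,dt\le C(M,T)N^{-3}.$$
\end{lemma}

\begin{proof}
Take $\beta=\Theta_n(-\omega)$ with $n=N/2$. Then $0\le\beta\le\omega^2$, $|\beta_\omega|\le2|\omega|$, and
$$\omega\beta-\tfrac12\omega^2\beta_\omega=-n|\omega|(|\omega|-n)\mathbf 1_{\{\omega<-n\}}\le-\tfrac14N^3\,\mathbf 1_{\{\omega\le-N\}}.$$
By \eqref{renid}, $\frac14N^3\int_0^T|\{x\in J(t):w\le-N\}|\,dt\le M^2+2M\int_0^T\|K\|_{L^2}dt$. Now let $J$ increase to $\rr$.
\end{proof}

Given a bounded function $k(t)$ and $\gamma\in\rr$, consider the linear system
\begin{equation}\label{lin}
\dot f=\tfrac12p,\qquad\dot p=kf,\qquad f(0)=1,\quad p(0)=\gamma .
\end{equation}
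Where $f\neq0$, the quotient $W=p/f$ solves the Riccati equation $\dot W=k-W^2/2$. For a smooth solution, with $k$ equal to the value of $K$ along a characteristic, $W$ is the slope and $f^2$ is the Jacobian of the flow. This linearization is classical (compare \cite{le}). The next lemma is what remains of it for a general weak solution.

\begin{lemma}\label{comp}
Let $k_-(t)$ and $k_+(t)$ be the minimum and the maximum of $K(t,\cdot)$ on $J(t)$. Let $(f_\pm,p_\pm)$ solve \eqref{lin} with $k=k_\pm$ and $\gamma=\gamma_\pm$. If $f_\pm>0$ on $[0,t_1]$ and $W_\pm=p_\pm/f_\pm$, then
$$\big|\{x\in J(t_1):W_-(t_1)<w(t_1,x)<W_+(t_1)\}\big|\ge f_-(t_1)^2\,\big|\{\xi\in J:\gamma_-<u_0'(\xi)<\gamma_+\}\big| .$$
\end{lemma}

\begin{proof}
Let $\phi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Apply Lemma \ref{ren} to
$$\beta=f_-^{-2}\,\phi\big(n(\omega-W_-)\big)\,\phi\big(n(W_+-\omega)\big).$$
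The derivative of $f_-^{-2}$ and the term $w\beta$ together contribute $(w-W_-)\beta\ge0$ to the integrand. The derivatives of the two cutoffs come with the factors
$$n\big[K-k_--\tfrac12(w^2-W_-^2)\big]\quad\text{and}\quad n\big[k_+-K+\tfrac12(w^2-W_+^2)\big].$$
These derivatives vanish unless $0<w-W_-<1/n$, respectively $0<W_+-w<1/n$. On these sets the two factors are bounded below uniformly in $n$, and the indicator functions of the sets tend to zero pointwise. Letting $n\to\infty$ in \eqref{renid} proves the lemma.
\end{proof}

Next we recall the results of \cite{bc1,bc2}, in the form in which we use them.

\begin{theorem}[Bressan-Constantin]\label{BC}
Let $u_0\in H^1(\rr)$ and $g=u_0'$. The conservative and the dissipative solution are global weak solutions with $\|u(t)\|_{H^1}\le\|u_0\|_{H^1}$. Convergence of the data in $H^1$ implies locally uniform convergence of these solutions. Each of them has a family of characteristics $y(t,\xi)$, locally absolutely continuous in $\xi$, with
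$$y(0,\xi)=\xi,\qquad\p_ty=u(t,y),\qquad\p_t[u(t,y)]=-\p_xP(t,y),$$
and with the following property. Let $(f,p)(t,\xi)$ solve \eqref{lin} with $k(t,\xi)=K(t,y(t,\xi))$ and $\gamma=g(\xi)$. Then for every $t$ and almost every $\xi$
\begin{equation}\label{lag}
\p_\xi y=\chi f^2,\qquad\p_\xi[u(t,y)]=\chi fp,\qquad\chi\doteq\mathbf 1_{\{t<\tau(\xi)\}}.
\end{equation}
Here $\tau\equiv\infty$ for the conservative solution, while for the dissipative solution $\tau(\xi)\in(0,\infty]$ is the first zero of $f(\cdot,\xi)$.
\end{theorem}

In \cite{bc1,bc2} the label is $\int_0^\xi(1+g^2)$ and the unknowns are $\mathsf v=2\arctan\p_xu$ and a density $\mathsf q$. For $t<\tau$, the substitution
$$(f,p)=\sqrt{\mathsf q(1+g^2)}\,\big(\cos\tfrac{\mathsf v}2,\ \sin\tfrac{\mathsf v}2\big)$$
turns their equations $\dot{\mathsf v}=k(1+\cos\mathsf v)-\sin^2\frac{\mathsf v}2$ and $\dot{\mathsf q}=(k+\frac12)\mathsf q\sin\mathsf v$ into \eqref{lin}.

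We note two consequences. Since $y$ is monotone in $\xi$ and $|y-\xi|\le MT$ for $t\le T$,
\begin{equation}\label{pull}
\|F(y(t,\cdot))\|_{W^{1,1}}\le C(M,T)\|F\|_{W^{1,1}} .
\end{equation}
Next, let $\mathcal E=u(t,y)^2f^2+p^2$. By \eqref{lag}, $(u^2+w^2)(t,y)\,\p_\xi y=\chi\mathcal E$ where $f\ne0$. The zeros of $f(\cdot,\xi)$ are isolated, so $f\neq0$ for almost every $(t,\xi)$. A direct computation gives $\chi\p_t\mathcal E=\p_\xi[(u^3-2Pu)(t,y)]$. Hence, for every bounded Lipschitz function $\phi(\xi)$,
\begin{equation}\label{energy}
\begin{split}
\int\phi\,\chi\mathcal E(t,\xi)\,d\xi&+\int_{\{\tau\le t\}}\phi\,p(\tau(\xi),\xi)^2\,d\xi\\
&=\int\phi\,(u_0^2+g^2)\,d\xi-\int_0^t\!\!\int\phi'\,(u^3-2Pu)(t',y)\,d\xi dt'.
\end{split}
\end{equation}

\section{Construction of the initial data}

In this section and the next we fix $1<s<2$, two times $0<t_0<T$, and a compact interval $I$. A \emph{ramp} is a continuous, piecewise affine function on $I$, with finitely many pieces and none of them constant, which takes a value $\le-3/t_0$ and a value $\ge0$. The restriction $s\le3/2$ enters Theorem \ref{loss} only through the following lemma.

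\begin{lemma}\label{dense}
If $s\le3/2$, the functions $v\in H^s(\rr)$ for which $v'|_I$ is a ramp are dense in $H^s(\rr)$.
\end{lemma}

\begin{proof}
It suffices to approximate $v\in C_0^\infty$. Since $H^{3/2}$ does not embed in $C^1$, every open interval supports smooth functions with arbitrarily small $H^{3/2}$ norm and arbitrarily large derivative at some point. After adding two of them with suitable signs, we may assume that $v'$ takes in $I$ a value $<-3/t_0$ and a value $>0$. Now approximate $v''$ in $L^2(I)$ by a nowhere vanishing step function and integrate twice. The resulting correction is small in $H^2(I)$, and it has an extension which is small in $H^2(\rr)$.
\end{proof}

Fix $v\in H^s(\rr)$ such that $G=v'|_I$ is a ramp. We add oscillations to $G$ on $n$ scales, where $n\ge4$. Put $g_0=G$ and call the affine pieces of $G$ the \emph{cells} of generation $0$. For $1\le m\le n$ we shall choose an integer $l_m$ and an odd integer $q_m$. Divide each cell of generation $m-1$ into $l_m$ equal intervals, the \emph{blocks} of generation $m$. Divide each block into $q_m$ equal intervals, the cells of generation $m$. Let $g_m$ be the continuous function which is affine on these cells and which, at the successive cell endpoints in a block $[\xi_1,\xi_2]$, takes the values
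$$g_{m-1}(\xi_1),\ g_{m-1}(\xi_2),\ g_{m-1}(\xi_1),\ \dots,\ g_{m-1}(\xi_2).$$
Set
$$\ee_m\doteq\frac1{l_1\cdots l_m},\qquad Q_m\doteq q_1\cdots q_m,\qquad h_m\doteq\frac{\ee_m}{Q_m},\qquad \ee_0=Q_0=1.$$
There is $L\ge1$, depending only on $G$, such that the following holds for $0\le m\le n$.
\begin{itemize}
\item[(i)] There are at most $L/h_m$ cells of generation $m$. Each has length at least $h_m/L$, and the oscillation of $g_m$ on it is at most $L\ee_m$.
\item[(ii)] On a cell of generation $m$, the function $g_n$ has the same endpoint values and the same distribution as the affine function $g_m$.
\end{itemize}
Property (ii) holds because each refinement preserves the endpoint values and the distribution on every block.

\step{Choice of the scales.} Let $\kappa=1/(n\log n)$. We choose $l_m$ and $q_m$ successively so that
\begin{equation}\label{scales}
l_m\ge n,\qquad q_m\ge n,\qquad\kappa\le\ee_mh_m^{-\alpha}\le2\kappa .
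\end{equation}
Note that $\ee_mh_m^{-\alpha}=\ee_m^{1-\alpha}Q_m^\alpha$. It is enough to take $l_m\ge n$ so large that $\ee_m^{1-\alpha}(nQ_{m-1})^\alpha<\kappa$, and then the least odd $q_m$ for which $\ee_m^{1-\alpha}Q_m^\alpha\ge\kappa$.

\step{Size of the perturbation.} Extended by zero, $g_m-g_{m-1}$ has $L^2$ norm at most $C\ee_m$ and $H^1$ norm at most $C\ee_m/h_m$, with $C=C(G)$. By interpolation its $H^\alpha$ norm is at most $C\kappa$. Its integral is zero. Let $v_n$ be the continuous function equal to $v$ outside $I$ with $v_n'=g_n$ on $I$. Then
\begin{equation}\label{close}
\|v_n-v\|_{H^s}\le Cn\kappa=\frac C{\log n}\longrightarrow0\quad\text{as }n\to\infty .
\end{equation}
Our data will be taken from the open balls
\begin{equation}\label{ball}
\mathcal U_n(v)\doteq\big\{u_0\in H^s(\rr):\ \|u_0-v_n\|_{H^s}^2<h_n\ee_n^2/n\big\}.
\end{equation}

\section{Estimating the $H^{s_*}$ norm from below}

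For a weak solution on $[0,T]$ and a compact interval $J$ let
$$\eta(J)\doteq\int_0^T\!\!\int_{J(t)}|\p_xK|\,dxdt .$$
This is an additive function of intervals. We shall prove the following estimate.

\begin{proposition}\label{lower}
Let $v'|_I$ be a ramp and let $R\ge1$. There is $n_0=n_0(v,I,R,t_0,T,s)$ with the following property. If $n\ge n_0$ and $u$ is a weak solution on $[0,T]$ such that $u_0\in\mathcal U_n(v)$ and
\begin{equation}\label{small}
T\int_0^T\max_{I(t)}|K|\,dt\le\frac1{100},\qquad\eta(I)\le1,
\end{equation}
then
$$\big|\{t\in[t_0,T]:\ [w(t)]^2_{\sigma,I(t)}\le R\}\big|\le C_1\eta(I)+\frac{C_2}R .$$
Here $C_1$ depends only on $t_0$ and $T$, and $C_2$ only on $M$ and $T$.
\end{proposition}

\begin{proof}
Below, $t\in[t_0,T]$ and $1\le m\le n$. The constants $c>0$, and the meaning of ``$n$ large'', depend only on $G$, $R$, $t_0$, $T$ and $s$.

\step{The breaking slope.} Suppose that $T\|k\|_{L^1(0,T)}\le1/100$. Let $a$ and $b$ solve $\ddot f=kf/2$ with $a(0)=\dot b(0)=1$ and $\dot a(0)=b(0)=0$. The corresponding integral equations give
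\begin{equation}\label{ab}
|a-1|,\quad|\dot b-1|,\quad|b/t-1|\ \le\ \tfrac1{100}\qquad\text{on }(0,T].
\end{equation}
They also show that $a$ and $b$ are Lipschitz functions of $k\in L^1$. Put $\Gamma_k=-2a/b$. Since $a\dot b-\dot ab=1$, we have $\dot\Gamma_k=2/b^2\ge T^{-2}$ on $(0,T]$. On $[t_0,T]$ we have, with $C_0=C_0(t_0,T)$,
\begin{equation}\label{Gam}
-3/t_0<\Gamma_k<0,\qquad|\Gamma_k-\Gamma_{\tilde k}|\le C_0\|k-\tilde k\|_{L^1}.
\end{equation}
The solution of \eqref{lin} is given by
\begin{equation}\label{fW}
f=a+\frac{\gamma b}2=\frac b2(\gamma-\Gamma_k),\qquad W=\frac pf=\frac{2\dot b}b-\frac4{b^2(\gamma-\Gamma_k)} .
\end{equation}
Thus $\Gamma_k(t)$ is the initial slope which breaks at time $t$, and $f>0$ on $[0,t]$ if $\gamma>\Gamma_k(t)$.

For $\xi\in I$ let $\Gamma(t,\xi)=\Gamma_k(t)$ with $k=K(\cdot,X(\cdot,\xi))$, and let
$$D(t,\xi)\doteq g_n(\xi)-\Gamma(t,\xi).$$
If $\xi,\xi'\in J\subset I$ and $k_\pm$ are as in Lemma \ref{comp}, then \eqref{Gam} gives
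\begin{equation}\label{osc}
|\Gamma(t,\xi)-\Gamma(t,\xi')|\le C_0\eta(J),\qquad|\Gamma(t,\xi)-\Gamma_{k_\pm}(t)|\le C_0\eta(J).
\end{equation}
Let $d(t,J)$ be the smaller of the values of $|D(t,\cdot)|$ at the two endpoints of $J$. Since $\p_tD\le-T^{-2}$,
\begin{equation}\label{sweep}
|\{t\in[t_0,T]:\ d(t,J)\le\lambda\}|\le4T^2\lambda,\qquad\lambda\ge0 .
\end{equation}

\step{Counting the active cells.} Call $J$ \emph{active} at time $t$ if $D(t,\cdot)>0$ at one endpoint of $J$ and $D(t,\cdot)\le0$ at the other. Let $A_m(t)$ be the number of active cells of generation $m$. By \eqref{Gam}, property (ii) and the definition of a ramp, $A_0(t)\ge1$. Let $B_m(t)$ be the number of blocks $J$ of generation $m$ with $d(t,J)\le C_0\eta(J)$.

Each active cell of generation $m-1$ contains an active block $J$. Suppose that $d(t,J)>C_0\eta(J)$. At the cell endpoints inside $J$, the function $g_n$ alternates between its values at the two ends of $J$. By \eqref{osc}, the sign of $D$ alternates as well, so all $q_m$ cells of $J$ are active. Therefore $A_m\ge q_m(A_{m-1}-B_m)$, and
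$$\frac{A_m(t)}{Q_m}\ge1-\sum_{j=1}^m\frac{B_j(t)}{Q_{j-1}} .$$
By \eqref{sweep} and the additivity of $\eta$, we have $\int B_j\,dt\le4T^2C_0\eta(I)$. Also $\sum_j1/Q_{j-1}\le3/2$. So Chebyshev's inequality gives
\begin{equation}\label{ex1}
A_m(t)\ge Q_m/2\quad\text{outside a set of times of measure at most }12T^2C_0\eta(I).
\end{equation}

\step{Counting the good cells.} Let $\theta=1/(RL)$ and $e_m=\theta\ee_m$. Call a cell $J$ of generation $m$ \emph{good} at time $t$ if it is active and
$$d(t,J)\ge e_m,\qquad C_0\eta(J)\le e_m/100 .$$
An active cell has $d(t,J)\le L\ee_m+C_0\eta(J)$, by (i), (ii) and \eqref{osc}. Hence an active cell which is not good satisfies
$$d(t,J)\le e_m+(1+100L/\theta)\,C_0\eta(J).$$
By \eqref{sweep} and (i), the time integral of the number of such cells is at most
$$4T^2\Big(\frac{Le_m}{h_m}+(1+100L/\theta)C_0\Big)\le\frac{8T^2Q_m}R$$
for $n$ large, since $Le_m/h_m=Q_m/R$ and $Q_m\ge n$. So their number is at most $Q_m/4$ outside a set of times of measure $32T^2/R$. Next put
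$$N_m\doteq\frac1{t^2e_m},\qquad S_m\doteq\{x:\ w(t,x)\le-10N_m\}.$$
Since $N_m\ge1/(T^2\ee_m)$, Lemma \ref{L3} gives $\int|S_m|\,dt\le C(M,T)\ee_m^3$. Combining these facts with \eqref{ex1}, we obtain a set of times $Z_m$, with
\begin{equation}\label{Zm}
2|Z_m|\le C_1\eta(I)+C_2/R,
\end{equation}
such that for $t\notin Z_m$ there are at least $Q_m/4$ good cells of generation $m$, and $|S_m|\le R\ee_m^3$.

\step{The slope in a good cell.} Let $E_m\doteq\{x:-50N_m<w(t,x)<-15N_m\}$. We claim that for $n$ large every good cell $J$ satisfies
\begin{equation}\label{two}
|J(t)\cap E_m|\ge\mu_m,\qquad|J(t)\setminus S_m|\ge\mu_m,\qquad\text{where }\mu_m\doteq c\,h_m\ee_m^2 .
\end{equation}
Let $\Gamma$ be the value of $\Gamma(t,\cdot)$ at the endpoint of $J$ where $D>0$. By \eqref{osc}, the range of $g_n$ on $J$ contains $[\Gamma,\Gamma+e_m]$. Let $(\gamma_-,\gamma_+)$ be either of the intervals
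$$\big(\Gamma+\tfrac1{10}e_m,\ \Gamma+\tfrac15e_m\big),\qquad\big(\Gamma+\tfrac12e_m,\ \Gamma+e_m\big).$$
By (i) and (ii), we have $\gamma_-+e_m/40<g_n<\gamma_+-e_m/40$ on a subset of $J$ of measure at least $\theta h_m/(20L^2)$. By \eqref{ball}, the set where $|u_0'-g_n|\ge e_m/40$ has measure at most $1600h_m/(n\theta^2)$. So for $n$ large
$$|\{\xi\in J:\ \gamma_-<u_0'(\xi)<\gamma_+\}|\ge c\,h_m .$$
Now apply Lemma \ref{comp}. Since $|\Gamma_{k_\pm}(t)-\Gamma|\le e_m/100$, formula \eqref{fW} shows that $f_\pm>0$ on $[0,t]$ and $f_-(t)\ge c\,\ee_m$. Also $0<2\dot b/b\le3/t\le3N_m$ for $n$ large. For the first interval, $\gamma_\pm-\Gamma_{k_\pm}(t)$ lies between $0.09e_m$ and $0.21e_m$, and \eqref{ab} and \eqref{fW} give $W_-\ge-50N_m$ and $W_+\le-15N_m$. For the second interval, $\gamma_--\Gamma_{k_-}(t)\ge0.49e_m$, which gives $W_-\ge-10N_m$. This proves \eqref{two}.

\step{The contribution of one generation.} Let $t\notin Z_m$. The intervals $J(t)$ do not overlap. Hence at least $Q_m/8$ good cells satisfy
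$$|J(t)\cap S_m|\le8R\ee_m^3/Q_m=8Rh_m\ee_m^2 .$$
Let $\delta_m=\mu_m+8Rh_m\ee_m^2$. For such a cell and any $x\in J(t)$ we have
$$\big|\{x'\in J(t)\setminus S_m:\ |x'-x|\le\delta_m\}\big|\ge\mu_m .$$
Indeed, if $J(t)\subset[x-\delta_m,x+\delta_m]$, this is \eqref{two}. Otherwise these two intervals share a length of at least $\delta_m$, of which $S_m$ occupies at most $\delta_m-\mu_m$. Since $|w(t,x)-w(t,x')|\ge5N_m$ for $x\in E_m$ and $x'\notin S_m$, we obtain
\begin{equation}\label{onegen}
\begin{split}
\int_{I(t)\cap E_m}\int_{I(t)}\frac{|w(t,x)-w(t,x')|^2}{|x-x'|^{1+2\sigma}}\,dx'dx
&\ge\frac{Q_m}8\cdot\frac{25N_m^2\mu_m^2}{\delta_m^{1+2\sigma}}\\
&\ge c\,\ee_m^{1-4\sigma}h_m^{-2\sigma}\ \ge\ c\,\kappa^{1-4\sigma}.
\end{split}
\end{equation}
The last step uses \eqref{exps} and \eqref{scales}.

\step{Summing the generations.} By \eqref{Zm}, the times which belong to more than $n/2$ of the sets $Z_1,\dots,Z_n$ form a set of measure at most $C_1\eta(I)+C_2/R$. Let $t$ be any other time in $[t_0,T]$. The sets $E_m$ are disjoint, because $N_{m+1}/N_m=l_{m+1}\ge4$. Adding the inequalities \eqref{onegen} gives
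$$[w(t)]_{\sigma,I(t)}^2\ge c\,n\kappa^{1-4\sigma}=c\,n^{4\sigma}(\log n)^{4\sigma-1},$$
which exceeds $R$ for $n$ large.
\end{proof}

\section{Estimating the increments of the slope from above}

In this section $u$ is the conservative or the dissipative solution, and we use the notation of Theorem \ref{BC}. The functions $f$ and $p$ are defined by \eqref{lin} for all $t$, also after the time $\tau(\xi)$.

We compare $g=u_0'$ with a function $\tilde g\in L^2(\rr)$ which is of class $C^1$, except possibly at one point where $|\tilde g|\to\infty$. (This exception is needed only in section 7.) Let $\tilde z=(\tilde f,\tilde p)$ solve \eqref{lin} with the same coefficient $k(t,\xi)$ and with $\gamma=\tilde g(\xi)$. For $0<\ee\le1$ define
$$\Lambda\doteq\Big(\frac{\tilde f^2+\tilde p^2}{\tilde f^2+\ee^2\tilde p^2}\Big)^{1/2},\qquad H(\xi)\doteq|\tilde g|+\int_0^T|k|\,dt,\qquad V(\xi)\doteq\int_0^T|\p_\xi k|\,dt .$$
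By \eqref{Kbd} and \eqref{pull}, with $C=C(M,T)$,
\begin{equation}\label{HV}
1\le\Lambda\le\min\{1/\ee,\ |\tilde z|/|\tilde f|\},\qquad\|H\|_{L^2}\le\|\tilde g\|_{L^2}+C,\qquad\|V\|_{L^1}\le C .
\end{equation}
We write $\langle\tilde g\rangle=(1+\tilde g^2)^{1/2}$.

\begin{lemma}\label{fixed}
There is $C=C(M,T)$ such that for every $t\in[0,T]$ and $\delta>0$
$$\|w(t,\cdot+\delta)-w(t)\|_{L^2}^2\le C\int\Big[\ee^4\Lambda^4H^2+\Lambda^2|g-\tilde g|^2+\delta\Lambda^3\Big(\frac{H|\tilde g'|}{\langle\tilde g\rangle^3}+V\Big)\Big]d\xi .$$
\end{lemma}

\begin{proof}
The fundamental matrix of \eqref{lin} and its inverse are bounded on $[0,T]$. Hence
\begin{equation}\label{zb}
C^{-1}\langle\tilde g\rangle\le|\tilde z|\le C\langle\tilde g\rangle,\qquad|\tilde p|\le CH,\qquad|f-\tilde f|+|p-\tilde p|\le C|g-\tilde g| .
\end{equation}
We approximate the slope $p/f$ by
$$\widetilde W(\xi)\doteq\frac{\tilde f\tilde p}{\tilde f^2+\ee^2\tilde p^2},\qquad\text{which satisfies}\quad|\widetilde W|\le\Lambda\frac{|\tilde p|}{|\tilde z|}\le\Lambda\min\Big\{1,\frac{CH}{\langle\tilde g\rangle}\Big\}.$$
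This function depends only on the line spanned by $\tilde z$, so it is continuous also at the exceptional point. Let $\xi(x)$ be the least $\xi$ with $y(t,\xi)=x$, and put $\tilde w(x)=\widetilde W(\xi(x))$.

\step{Estimating the error.} By \eqref{lag}, $w(t,y)=p/f$ almost everywhere on the set where $\p_\xi y>0$. Changing variables gives
$$\|w(t)-\tilde w\|_{L^2}^2\le\int|p-\widetilde Wf|^2\,d\xi .$$
We have $|\tilde p-\widetilde W\tilde f|=\ee^2|\tilde p|^3/(\tilde f^2+\ee^2\tilde p^2)\le\ee^2\Lambda^2|\tilde p|$. Together with \eqref{zb} this gives
\begin{equation}\label{err}
\|w(t)-\tilde w\|_{L^2}^2\le C\int\big[\ee^4\Lambda^4H^2+\Lambda^2|g-\tilde g|^2\big]d\xi .
\end{equation}

\step{Estimating the variation.} Since $V\in L^1$, the fundamental matrix is absolutely continuous in $\xi$. Differentiating \eqref{lin} in $\xi$ we find
$$\tilde f\,\p_\xi\tilde p-\tilde p\,\p_\xi\tilde f=\tilde g'+\int_0^t\tilde f^2\,\p_\xi k\,dt' .$$
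Therefore
$$|\p_\xi\widetilde W|=\frac{|\tilde f^2-\ee^2\tilde p^2|}{(\tilde f^2+\ee^2\tilde p^2)^2}\,\big|\tilde f\,\p_\xi\tilde p-\tilde p\,\p_\xi\tilde f\big|\le C\Lambda^2\Big(\frac{|\tilde g'|}{\langle\tilde g\rangle^2}+V\Big).$$
As $\xi(x)$ is monotone, the total variation of $\tilde w|\tilde w|$ is at most that of $\widetilde W|\widetilde W|$. Using the elementary inequality $|\omega-\omega'|^2\le2\big|\omega|\omega|-\omega'|\omega'|\big|$, we get
$$\|\tilde w(\cdot+\delta)-\tilde w\|_{L^2}^2\le4\delta\int|\widetilde W\,\p_\xi\widetilde W|\,d\xi\le C\delta\int\Lambda^3\Big(\frac{H|\tilde g'|}{\langle\tilde g\rangle^3}+V\Big)d\xi .$$
This and \eqref{err} prove the lemma.
\end{proof}

The factor $\Lambda$ is large only near the zeros of $\tilde f$. These are crossed at a definite speed, so we gain by averaging in time.

\begin{proposition}\label{upper}
Let $1<s\le2$, $u_0\in H^s(\rr)$ and $0<d\le1$. Let $\nu$ be a positive measure on $[0,T]$ such that $\nu(J)\le|J|^d$ for all intervals $J$. Then
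$$\int\|w(t,\cdot+\delta)-w(t)\|_{L^2}^2\,d\nu(t)\le C\delta^{2\sigma d},\qquad0<\delta\le1,$$
where $C$ depends only on $T$ and on a bound for $\|u_0\|_{H^s}$.
\end{proposition}

\begin{proof}
Take $\tilde g=j_h*g$ with $0<h\le1$. Then
$$\|\tilde g\|_{L^2}\le C,\qquad\|g-\tilde g\|_{L^2}\le Ch^\alpha,\qquad\|\tilde g'\|_{L^2}\le Ch^{\alpha-1}.$$
Fix $\xi$ and let $\zeta=\tilde f/\tilde p$ and $\zeta_0=1/(2M+1)$. On the set of times where $|\zeta|<\zeta_0$ we have
$$\dot\zeta=\tfrac12-k\zeta^2\in\big[\tfrac14,\tfrac34\big].$$
Each component of this set which contains neither $0$ nor $T$ has length at least $2\zeta_0$. So the number of components is bounded. For $\lambda>2/\zeta_0$, the inequality $\Lambda>\lambda$ implies $|\zeta|\le2/\lambda$, which confines $t$ to a bounded number of intervals of length at most $16/\lambda$. Hence $\nu\{t:\Lambda>\lambda\}\le C\lambda^{-d}$ for all $\lambda\ge1$. Since $\Lambda\le1/\ee$, it follows that
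$$\int\Lambda^j\,d\nu\le C\ee^{d-j},\qquad j=2,3,4,$$
uniformly in $\xi$. Now Lemma \ref{fixed}, \eqref{HV} and the Cauchy-Schwarz inequality give
$$\int\|w(t,\cdot+\delta)-w(t)\|_{L^2}^2\,d\nu\le C\ee^d\big(1+\ee^{-2}h^{2\alpha}+\delta\ee^{-3}h^{\alpha-1}\big).$$
It remains to choose $h=\delta^{1/(1+2\alpha)}$ and $\ee=h^\alpha=\delta^{2\sigma}$.
\end{proof}

\section{Loss of regularity in $H^s(\rr)$ for $1<s\le3/2$}

\begin{proof}[Proof of Theorem \ref{loss}]
Let $I$ have rational endpoints, let $0<t_0<T$ be rational, and let $R$ be a positive integer. Denote by $\mathcal O(I,t_0,T,R)$ the union of the balls $\mathcal U_n(v)$, over all $v$ for which $v'|_I$ is a ramp and all $n\ge n_0(v,I,R,t_0,T,s)$. This set is open, and it is dense by Lemma \ref{dense} and \eqref{close}. By Baire's theorem, the intersection $\mathcal G$ of these countably many sets is a dense $G_\delta$.

Let $u$ be a weak solution with $u_0\in\mathcal G$. It suffices to prove the assertions on $[t_0,T]$, for rational $0<t_0<T$ in its interval of existence. The conclusion of Proposition \ref{lower} holds for every integer $R$ and every rational interval $I$ satisfying \eqref{small}.

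\step{Loss at almost every time.} Take $I=[j,j+1]$. Both $\eta(I)$ and $\int_0^T\max_{I(t)}|K|\,dt$ are bounded by
$$\int_0^T\!\!\int_{j-MT}^\infty|\p_xK|\,dxdt,$$
which tends to zero as $j\to\infty$ by \eqref{Kbd}. So \eqref{small} holds for large $j$, and in the limit
$$\big|\{t\in[t_0,T]:\ [w(t)]_\sigma^2\le R\}\big|\le C_2/R .$$
The sets on the left increase with $R$, so they all have measure zero. Thus $u(t)\notin H^{1+\sigma}=H^{s_*}$ for almost every $t$.

\step{Local loss.} If $T\le1/(10M)$, the first condition in \eqref{small} holds for every $I$, by \eqref{Kbd}. Since $\eta$ is finite and additive, any rational interval $I_0$ contains rational intervals $I$ with $\eta(I)$ arbitrarily small. As before, it follows that $[w(t)]_{\sigma,I_0(t)}=\infty$ for almost every $t$, simultaneously for all rational $I_0$. Every open interval of length greater than $2Mt$ contains one of the intervals $I_0(t)$.
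\end{proof}

\begin{proof}[Proof of Theorem \ref{reg}]
We have
$$[w]_{r-1}^2=2\int_0^\infty\|w(\cdot+\delta)-w\|_{L^2}^2\,\delta^{1-2r}\,d\delta,\qquad\|u(t)\|_{H^1}\le\|u_0\|_{H^1}.$$
Hence, for $\nu$ as in Proposition \ref{upper},
\begin{equation}\label{nu}
\int\|u(t)\|_{H^r}^2\,d\nu(t)\le C\qquad\text{if }0<r-1<\sigma d .
\end{equation}
Taking for $\nu$ the Lebesgue measure, with $d=1$, gives the bound in $L^2([0,T];H^r)$.

\step{The exceptional times.} The set in \eqref{dim} is Borel, since $\|u(t)\|_{H^r}$ is lower semicontinuous in $t$. Suppose that its dimension exceeds some $d>(r-1)/\sigma$. By Frostman's lemma, a compact subset of it carries a nonzero measure $\nu$ with $\nu(J)\le|J|^d$ for all intervals $J$. This contradicts \eqref{nu}.

\step{Continuity.} Let $u_0^n\to u_0$ in $H^s$. By Theorem \ref{BC}, $u^n\to u$ locally uniformly. Apply \eqref{energy} with $0\le\phi\le1$, where $\phi=0$ for $|\xi|\le\rho$, $\phi=1$ for $|\xi|\ge2\rho$, and $|\phi'|\le1/\rho$. Using \eqref{pull} for the last term, we get
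$$\int_{|x|>2\rho+MT}|u^n(t)|^2\,dx\le\int_{|x|>\rho}\big(|u_0^n|^2+|\p_xu_0^n|^2\big)dx+\frac C\rho,\qquad0\le t\le T,$$
where $M=\sup_n\|u^n_0\|_{H^1}$. The right side tends to zero as $\rho\to\infty$, uniformly in $n$. So $u^n\to u$ in $C([0,T];L^2)$. The sequence is bounded in $L^2([0,T];H^{r'})$ for $r<r'<s_*$, and interpolation gives convergence in $L^2([0,T];H^r)$.
\end{proof}

\section{Existence and uniqueness in $H^s(\rr)$ and the exponent $7/6$}

\begin{proof}[Proof of Theorem \ref{thr}]
Suppose first that $u\in C([0,T];H^s)$ is a solution and $s\ge7/6$. Then $w\in L^\infty([0,T];L^3)$, by the embedding $H^{1/6}\subset L^3$. We may therefore use \eqref{renid} with $\beta=(W(t)-\omega)_+^2$, for $W$ of class $C^1$, and with $\beta=\varphi(t,x)\omega^2$, for $\varphi\in C_0^1$. To see this, replace the squares by $\Theta_n(W-\omega)$ and $\Theta_n(\omega)+\Theta_n(-\omega)$, and let $n\to\infty$ using dominated convergence.

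\step{Necessity of the lower bound.} Let $\dot W=M^2-W^2/2$ and $W(0)=-A$. For $A$ large, $W$ is negative and blows up at a time $t_*<T$, with $\int_0^{t_*}|W|\,dt=\infty$. For $\beta=(W-\omega)_+^2$ the integrand in \eqref{renid} equals
$$2(M^2-K)(W-w)_+-W\beta\ \ge\ |W|\beta .$$
So $Y(t)=\int_{J(t)}(W-w)_+^2\,dx$ satisfies $Y(t)\ge Y(0)+\int_0^t|W|\,Y\,dt'$ for $t<t_*$. But $Y\le M^2$, and hence $Y(0)=0$. As $J$ is arbitrary, $u_0'\ge-A$ almost everywhere.

\step{Uniqueness.} The choice $\beta=\varphi\omega^2$ gives the balance law
$$\p_t(w^2)+\p_x(uw^2)=2Kw,$$
with the traces $w(0)^2$ and $w(T)^2$ at $t=0$ and $t=T$. Continue $u$ beyond $T$ by the conservative solution with datum $u(T)$. The result is a global weak solution which satisfies this balance law with initial value $(u_0')^2$. By \cite[Theorem 2]{bcz} there is only one such solution.

\step{Sufficiency of the lower bound.} Let $u_0\in H^s$ with $g=u_0'\ge-A$, and let $u$ be the conservative solution. With $a$, $b$ as in section 4, we have $f=a+gb/2$ and $p=2\dot a+g\dot b$. For small $T$, \eqref{ab} gives
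\begin{equation}\label{onesided}
f\ge c(1+tg_+),\qquad-C\le\frac pf=\p_t\log f^2\le\frac Ct,\qquad0<t\le T .
\end{equation}
Fix $t_1\in[0,T]$. For $t\in[0,T]$, let $\lambda(t)$ be the supremum of $f(t',\xi)^2/f(t,\xi)^2$ over all $\xi$ and all $t'$ between $t_1$ and $t$. By \eqref{onesided}, $\lambda(t)\le e^{CT}$ for $t\ge t_1$, and $\lambda(t)\to1$ as $t\to t_1$. By \eqref{lag}, for these $t'$,
\begin{equation}\label{dist}
|y(t',\xi)-y(t',\xi')|\le\lambda(t)\,|y(t,\xi)-y(t,\xi')| .
\end{equation}
Let $\Omega=p(t,\xi)f(t,\xi')-f(t,\xi)p(t,\xi')$. From \eqref{lag} and \eqref{lin} we get
$$[w(t)]_\alpha^2=\iint\frac{\Omega^2\,d\xi d\xi'}{|y(t,\xi)-y(t,\xi')|^{1+2\alpha}},\qquad\p_t\Omega=\big(k(t,\xi)-k(t,\xi')\big)f(t,\xi)f(t,\xi').$$
Minkowski's inequality, \eqref{dist} and a change of variables now give
$$[w(t)]_\alpha\le\lambda(t)^{\frac12+\alpha}\Big([w(t_1)]_\alpha+\Big|\int_{t_1}^t[K(t')]_\alpha\,dt'\Big|\Big).$$
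By \eqref{Kbd}, $[K]_\alpha$ is bounded. Taking $t_1=0$ shows that $u$ is bounded in $H^s$, and hence weakly continuous in $H^s$. For general $t_1$ we obtain $\limsup_{t\to t_1}[w(t)]_\alpha\le[w(t_1)]_\alpha$. Since $(\|u\|_{L^2}^2+[\p_xu]_\alpha^2)^{1/2}$ is an equivalent Hilbert norm on $H^s$, it follows that $u\in C([0,T];H^s)$. This proves (a).

\step{Non-uniqueness for $s<7/6$.} Let $u_0=|x|^{2/3}\varphi(x)$, where $\varphi\in C_0^\infty$ equals $1$ on $[-1,1]$. Let $u$ be the conservative or the dissipative solution, and let $T\le1$ be small. We apply Lemma \ref{fixed} with $\tilde g=g=u_0'$.

For $|\xi|\ge1$ the function $g$ is bounded, so $f\ge1/2$ and $\Lambda\le C$. By \eqref{HV}, this region contributes at most $C(\ee^4+\delta)$. For $|\xi|\le1$ we use the variable $\zeta=1/g=\frac32\xi^{1/3}$, for which $d\zeta=\frac98g^2d\xi$. By \eqref{lag},
$$|\p_\xi k|\le2\|u\|_{L^\infty}|fp|+\|\p_xP\|_{L^\infty}f^2\le Cg^2 .$$
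So $k$ is Lipschitz in $\zeta$. Since $|g'|\le Cg^4$, we also have
$$H^2+\frac{H|g'|}{\langle g\rangle^3}+V\le Cg^2 .$$
Furthermore $f/g=a\zeta+b/2$, where $a-1$, $\p_\zeta a$ and $\p_\zeta b$ are $O(T^2)$. Hence $\p_\zeta(f/g)\ge1/2$ for small $T$. Since $\Lambda\le\min\{1/\ee,\ C|g/f|\}$, we get $\int\Lambda^j\,d\zeta\le C\ee^{1-j}$ for $j=3,4$. With $\ee=\delta^{1/3}$, Lemma \ref{fixed} gives
$$\|w(t,\cdot+\delta)-w(t)\|_{L^2}^2\le C(\ee+\delta\ee^{-2})\le C\delta^{1/3},\qquad0\le t\le T,\quad0<\delta\le1 .$$
Thus both solutions are bounded in $H^s$ for every $s<7/6$. They are continuous in $L^2$, so by interpolation they belong to $C([0,T];H^s)$ for every $s<7/6$.

Finally, we check that the two solutions differ. By \eqref{energy} with $\phi=1$, the conservative solution satisfies $\|u(t)\|_{H^1}=\|u_0\|_{H^1}$ for almost every $t$. For the dissipative solution, fix $t\in(0,T]$. For all $\xi<0$ close to $0$ we have $a\zeta+b/2>0$ and $g<0$, so that $f(t,\xi)<0$ and $\tau(\xi)<t$. Since $p\ne0$ at the zeros of $f$, \eqref{energy} gives $\|u(t)\|_{H^1}<\|u_0\|_{H^1}$. This proves (b).
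\end{proof}

\end{document}
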